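\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate, fullpage}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\iEnd}{\underline{\operatorname{End}}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wh}{\widehat}

\title{Galois symmetry for fusion categories and quantum subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
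We extend the Galois symmetry of modular categories to all pseudo-unitary fusion categories and their module categories. No braiding is assumed. As a consequence, for $\ell$ coprime to the Frobenius--Schur exponent, the $\ell$-th indicators of a pseudo-unitary fusion category $\cC$ are the multiplicities of a separable algebra in $\cC$. For unitary $\cC$ this gives a subfactor of index $\dim(\cC)/\sigma(\dim(\cC))$ for every Galois automorphism $\sigma$. In type $A$ we show that Galois automorphisms permute the vertices of the fusion graphs of all module categories over $\cC(\mathfrak{sl}_N,k)$, compatibly with the Adams operations. This explains the rationality of structure constants observed by Petkova and Zuber for $\mathfrak{sl}_2$, and gives its generalisation to all $N$.
\end{abstract}
\maketitle

\section{Introduction}

The quantum subgroups of $\cC(\mathfrak{g},k)$, and more generally its module categories, are studied through two kinds of combinatorial data. The first is the modular invariant. It is tightly constrained by the Galois symmetry of modular data \cite{dBG,CG}, which underlies Gannon's level bound \cite{Gan23}. The second is the fusion graph. It is the starting point of the classification of 1-super-transitive \'etale algebras by Edie-Michell and Katumba \cite{EMK}, and it is the basic invariant in the classification of subfactors.

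It is natural to ask for a Galois symmetry on the side of graphs. The usual proof needs a symmetric $S$-matrix, so it says nothing about the simple objects of a module category, or of an unbraided category such as $\cC(\mathfrak{g},k)_A$. There are nevertheless signs of such a symmetry. Petkova and Zuber \cite{PZ} noticed that the structure constants of the Pasquier algebras of the $ADE$ graphs are square roots of rational numbers, and Gannon discusses this rationality for more general graphs in \cite[Section 3.4]{Gan02}. The furthest extension of Galois symmetry that we know of is to pseudo-unitary braided categories, by Johnson-Freyd \cite{JF} and Schopieray \cite{Scho}. In this paper we remove the braiding.

Throughout, $\cC$ is a pseudo-unitary fusion category over $\mathbb{C}$ with its positive spherical structure, $K(\cC)$ is its Grothendieck ring, and $D=\dim(\cC)$. We fix a field automorphism $\sigma$ of $\mathbb{C}$. Module categories are semisimple and indecomposable.

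\begin{defn}
Let $\cM$ be a $\cC$-module category. For $U\in\cC$ and $Y,Y'\in\Irr(\cM)$ we put
\[ N_U(Y,Y')=\dim\Hom_{\cM}(Y',U\otimes Y), \]
and we extend this linearly in $U$. We write $d_Y$ for the Frobenius--Perron dimension of $Y$, scaled so that $\sum_Y d_Y^2=D$.
\end{defn}

We can now state the symmetry.

\begin{thm}\label{thm:main}
There exist a pseudo-unitary fusion category $\wh\cC$ whose centre has the same modular data as the centre of $\cC$, a ring isomorphism $\psi:K(\cC)\to K(\wh\cC)$, and a bijection $\cM\mapsto\wh\cM$ between the equivalence classes of module categories over $\cC$ and over $\wh\cC$, with the following property. For every $\cM$ there are a bijection $Y\mapsto\wh Y$ from $\Irr(\cM)$ to $\Irr(\wh\cM)$ and signs $\epsilon(Y)$ such that
\begin{enumerate}[(i)]
\item $\sigma\big(d_Y/\sqrt D\big)=\epsilon(Y)\,d_{\wh Y}/\sqrt D$, and
\item $N_{\psi(U)}(\wh Y,\wh{Y'})=\epsilon(Y)\epsilon(Y')\,N_U(Y,Y')$ for all $U\in\cC$.
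\end{enumerate}
\end{thm}

\begin{rmk}
The regular module need not be sent to the regular module, so the symmetry cannot in general be seen inside one fusion category. For instance, the even part of the $E_6$ subfactor has squared dimensions $1$, $1$, $4+2\sqrt3$. If $\sigma(\sqrt3)=-\sqrt3$, then (i) turns these into $2+\sqrt3$, $2+\sqrt3$, $2$. These are the squared dimensions of the odd vertices of $E_6$.
\end{rmk}

Since the symmetry moves the regular module, it can be used to construct module categories. Let $F:\cZ(\cC)\to\cC$ be the forgetful functor, and let $\one_\sigma$ be the image of the unit under the usual Galois permutation of $\Irr(\cZ(\cC))$. Write $\nu_\ell$ for the $\ell$-th Frobenius--Schur indicator. The next theorem involves only $\cC$ itself.

\begin{thm}\label{thm:alg}
There is a simple object $Y$ in a $\cC$-module category $\cM$ such that $\iEnd(Y)\cong F(\one_\sigma)$ and $Y$ freely generates $K(\cM)$ over $K(\cC)$. In particular:
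\begin{enumerate}[(i)]
\item $\cC$ contains a connected separable algebra of dimension $D/\sigma(D)$. If $\cC$ is unitary, this number is the index of an irreducible finite depth subfactor.
\item For every $\ell\geq1$ coprime to the Frobenius--Schur exponent of $\cC$, the object $\bigoplus_{U\in\Irr(\cC)}\nu_\ell(U)\cdot U$ has the structure of a connected separable algebra.
\end{enumerate}
\end{thm}

For example, if the exponent is odd then the sum of all self-dual simple objects is an algebra. The following table illustrates the theorem. In the last two rows $D$ is irrational and $\sigma(D)\neq D$.
\[
\begin{tabular}{c|c}
$\cC$ & The algebra of Theorem~\ref{thm:alg}\\\hline\hline
modular & $X\otimes X^*$, with $X$ the Galois image of $\one\in\cC$\\\hline
near-group of type $G+m$ & $\one\oplus (m/|G|)\cdot\rho$\\\hline
extended Haagerup & dimension $49.39\ldots$ or $177.70\ldots$
\end{tabular}
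\]
For $m=|G|$ the second row gives the $2^G1$ subfactors studied by Izumi \cite{Izu}. The numbers in the third row agree numerically with the squared dimensions of the Jones--Wenzl objects $f^{(4)}$ and $f^{(6)}$ of \cite{BMPS}.

In type $A$ we can identify $\wh\cC$ and $\psi$.

\begin{thm}\label{thm:typeA}
Let $\cC=\cC(\mathfrak{sl}_N,k)$ with $N,k\geq2$, and suppose that $\sigma$ raises the $2N(N+k)$-th roots of unity to the power $\ell$. Then in Theorem~\ref{thm:main} we may take $\wh\cC=\cC$, with $\psi$ the Adams operation $\psi^\ell$. Moreover $\wh\cM$ has the same modular invariant as $\cM$.
\end{thm}

So $\sigma$ permutes the vertices of the fusion graphs belonging to a given modular invariant. Corollary~\ref{cor:pasq} deduces the rationality statement for Pasquier algebras. Proposition~\ref{prop:mod} gives a version for all pseudo-unitary modular categories, and so for every $\cC(\mathfrak{g},k)$.

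\begin{rmk}
In general we do not prove that $\wh\cC$ is equivalent to $\cC$, or that it is unitary when $\cC$ is. Our results also do not settle the conjectures on super-transitivity in \cite{EMK}.
\end{rmk}

The paper is organised as follows.

In Section~\ref{sec:pre} we collect the results that we quote, on modular data, Lagrangian algebras, and the Grothendieck--Teichm\"uller group $\wh{GT}$.

In Section~\ref{sec:conv} we encode a module category in a convolution algebra $\Hom(C,B)$. Here $B$ is a commutative algebra and $C$ is a cocommutative coalgebra in $\cZ(\cC)$. This material is essentially due to Ostrik \cite{Ost} and Shimizu \cite{Shi}. What matters for us is that the convolution product does not involve the associator.

In Section~\ref{sec:twist} we change the associator and braiding of $\cZ(\cC)$ by an element of $\wh{GT}$, following Drinfeld \cite{Dri}, and we change scalars by $\sigma$. For a suitable element the two effects cancel on the modular data. Commutative algebras and cocommutative coalgebras keep their structure maps under the twist. An infinitesimal version of this last fact was used by \v{S}evera \cite{Sev}. The general strategy of transporting an operation on braid representations to the whole category also appears in work of Godfard \cite{God}.

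In Section~\ref{sec:sym} we prove Theorems~\ref{thm:main} and~\ref{thm:alg}. The convolution algebra is unaffected by the twist but is conjugated by $\sigma$, and this discrepancy is the Galois symmetry.

In Section~\ref{sec:A} we specialise to modular categories and to type $A$.

\section{Preliminaries}\label{sec:pre}

Our general reference for tensor categories is \cite{EGNO}.

\subsection{Modular Data}

Let $\cZ$ be a modular category over $\mathbb{C}$ with braiding $c$, twists $\theta_X$ and dimensions $d_X$. Put $T=\operatorname{diag}(\theta_X)$ and $S_{XY}=\Tr(c_{Y,X}c_{X,Y})/\sqrt{\dim\cZ}$. The twists are roots of unity, and
\begin{equation}\label{eq:traces}
\Tr(c_{Y,X}c_{X,Y})=\theta_X^{-1}\theta_Y^{-1}\sum_Z N_{XY}^Z\theta_Zd_Z,\qquad \Tr(c_{X,X})=\theta_Xd_X
\end{equation}
\cite[Chapter 8]{EGNO}. The dimensions are real and $S$ is unitary, even when $\cZ$ is not pseudo-unitary \cite[Section 2]{ENO}.

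By \cite{dBG,CG} there is a permutation $X\mapsto X_\sigma$ of $\Irr(\cZ)$ with $\sigma(S_{XY})=\pm S_{X_\sigma Y}$, where the sign depends only on $X$. For $\cZ=\cZ(\cC)$ we have $S_{\one Z}=d_Z/D$. As $D$ is totally positive, the sign for $X=\one$ is $+$. Hence
\begin{equation}\label{eq:unit}
\sigma(d_Z/D)=S_{\one_\sigma Z}\qquad\text{and}\qquad d_{\one_\sigma}=D/\sigma(D).
\end{equation}
Multiplication by $\one_\sigma$ on $K(\cZ)$ has eigenvalues $\sigma(S_{\one Z})/S_{\one Z}=\pm S_{\one Z_\sigma}/S_{\one Z}$. Their product is $\pm1$, so $\one_\sigma$ is a unit of the ring $K(\cZ)$.

\subsection{Module Categories and Lagrangian Algebras}\label{sub:lag}

An algebra in a fusion category over $\mathbb{C}$ is separable if and only if its category of modules is semisimple \cite[Proposition 2.7]{DMNO}. By the main theorem of \cite{CST}, this holds if and only if it is a product of simple algebras. We record the case that we need.

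\begin{lem}\label{lem:simple}
A connected algebra in a fusion category over $\mathbb{C}$ is separable if and only if it has no non-zero proper two-sided ideal.
\end{lem}

A connected \'etale algebra $B$ in a modular category $\cZ$ is \emph{Lagrangian} if $\operatorname{FPdim}(B)^2=\operatorname{FPdim}(\cZ)$. Let $I$ be the right adjoint of $F$. We use the following facts.
\begin{enumerate}[(L1)]
\item If $A\in\cZ$ is Lagrangian, there is a braided equivalence $\cZ\simeq\cZ(\cZ_A)$ which takes $A$ to $I(\one)$ \cite[Section 4]{DMNO}.
\item There is a bijection $\cM\mapsto B_\cM$ from equivalence classes of $\cC$-module categories to isomorphism classes of Lagrangian algebras in $\cZ(\cC)$, and $B_\cC=I(\one)$ \cite[Proposition 4.8]{DMNO}.
\item For $B=B_\cM$ we have $F(B)=\bigoplus_{Y\in\Irr(\cM)}\iEnd(Y)$ as algebras. The resulting natural action $\iota_Y:F(B)\otimes Y\to Y$ satisfies
\[ \iota_{U\otimes Y}=(\id_U\otimes\iota_Y)\circ(c_{B,U}\otimes\id_Y), \]
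where $c_{B,U}$ is the half-braiding \cite[Section 3]{Shi}.
\item As $\cC$ is pseudo-unitary, $\cM$ has a trace with $\Tr(\id_Y)=d_Y$ which is compatible with the partial traces $\tr_U$ over objects $U\in\cC$ \cite{Scha}.
\end{enumerate}
The Frobenius--Perron theorem also gives
\begin{equation}\label{eq:FP}
\sum_{U\in\Irr(\cC)}d_U\,N_U(Y,Y')=d_Yd_{Y'}.
\end{equation}

\subsection{The Grothendieck--Teichm\"uller Group}\label{sub:GT}

Let $\wh F_2$ be the free profinite group on $x,y$. An element of $\wh{GT}$ is a pair $(\lambda,f)$, with $\lambda\in\wh{\mathbb{Z}}^\times$ and $f$ in the commutator subgroup of $\wh F_2$, which satisfies two conditions. The first is that $x^\lambda$ and $f^{-1}y^\lambda f$ generate $\wh F_2$ topologically. The second is a list of relations in the profinite pure braid groups on three and four strands.

These relations have the following meaning \cite[Section 4]{Dri} (see also \cite{Enr}). Take a braided monoidal category with associator $a$, in which the actions of the pure braid groups extend continuously to their profinite completions. Let $x$ and $y$ act on $(X\otimes Y)\otimes Z$ by the double braidings of $X,Y$ and of $Y,Z$. Then
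\begin{equation}\label{eq:GT}
a'=a\circ f(x,y),\qquad c'_{X,Y}=c_{X,Y}\circ(c_{Y,X}c_{X,Y})^{(\lambda-1)/2}
\end{equation}
satisfy the pentagon and hexagon axioms. The functor $\otimes$ and the unit constraints are unchanged.

There is a homomorphism $\operatorname{Gal}(\overline{\mathbb{Q}}/\mathbb{Q})\to\wh{GT}$ whose first coordinate is the cyclotomic character \cite{Dri,Iha}. Hence \emph{every} $\lambda\in\wh{\mathbb{Z}}^\times$ occurs in an element of $\wh{GT}$.

\section{The Convolution Product}\label{sec:conv}

In this section $\cZ=\cZ(\cC)$. Let $C=I(\one)^*$ be the coalgebra dual to $I(\one)$, with coproduct $\Delta$. It is the value at $\one$ of the left adjoint of $F$. So we may identify
\[ \Hom_\cZ(C,Z)=\Hom_\cC(\one,F(Z)), \]
and then $(\phi\otimes\phi')\circ\Delta$ on the left corresponds to $\phi\otimes\phi'$ on the right.

\begin{defn}
For an algebra $(B,m)$ in $\cZ$, the \emph{convolution product} on $\Hom_\cZ(C,B)$ is $\phi*\phi'=m\circ(\phi\otimes\phi')\circ\Delta$. For $U\in\cC$, we use the Yoneda lemma to define $o_U\in\End_\cZ(C)$ by
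\[ \phi\circ o_U=\tr_U\big(c_{Z,U}\circ(\phi\otimes\id_U)\big)\qquad\text{for all }\phi:\one\to F(Z). \]
\end{defn}

Let $e\in\End_\cZ(C)$ be the projection onto the summand $\one$. For $Z\in\Irr(\cZ)$, let $\chi_Z(U)$ be the trace of $o_U$ acting on $\Hom_\cZ(C,Z)$.

\begin{prop}\label{prop:conv}
The following hold.
\begin{enumerate}[(a)]
\item The convolution algebra $\Hom_\cZ(C,B_\cM)$ is the algebra of functions on $\Irr(\cM)$, and
\[ (\phi\circ o_U)(Y)=\sum_{Y'}N_U(Y,Y')\frac{d_{Y'}}{d_Y}\phi(Y'). \]
\item The map $U\mapsto o_U$ is an algebra isomorphism $K(\cC)\otimes\mathbb{C}\to\End_\cZ(C)$.
\item We have $(\phi\circ e)(Y)=\sum_{Y'}\frac{d_{Y'}^2}{D}\phi(Y')$.
\item For $W,Z\in\Irr(\cZ)$, the element $o_{F(W)}$ acts on $\Hom_\cZ(C,Z)$ by the scalar $S_{WZ}/S_{\one Z}$.
\item The coefficient of $\one$ in $u\in K(\cC)\otimes\mathbb{C}$ is $[u:\one]=\sum_Z\frac{d_Z}{D}\chi_Z(u)$.
\end{enumerate}
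\end{prop}
\begin{proof}
(a) A morphism $\phi:\one\to F(B_\cM)$ gives the natural endomorphism $\phi_Y=\iota_Y\circ(\phi\otimes\id_Y)$, which is a scalar $\phi(Y)$ when $Y$ is simple. By (L3) this identifies the convolution algebra with the algebra of functions. The formula in (L3) gives $(\phi\circ o_U)_Y=\tr_U(\phi_{U\otimes Y})$. Now take the trace of both sides using (L4).

(b) Take $\cM=\cC$. Then $B_\cM\cong C$ as objects, since connected \'etale algebras are self-dual. So $\End_\cZ(C)$ acts faithfully on $\Hom_\cZ(C,B_\cM)$ and has dimension $|\Irr(\cC)|$. By (a) we have $o_Uo_V=o_{U\otimes V}$. Evaluating at $Y=\one$ shows that the $o_U$ with $U$ simple are linearly independent.

(c) The element $o_U$ acts on $\Hom_\cZ(C,\one)$ by $d_U$. So under (b), $e$ is the central idempotent of the character $U\mapsto d_U$, which is $\frac1D\sum_Ud_UU$. The claim follows from (a) and \eqref{eq:FP}.

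(d) Naturality of the half-braiding of $W$ gives $\phi\otimes\id_W=c_{W,Z}\circ(\id_W\otimes\phi)$. Hence $\phi\circ o_{F(W)}=\tr_W(c_{Z,W}c_{W,Z})\circ\phi$.

(e) By (b), the non-zero spaces $\Hom_\cZ(C,Z)$ are the irreducible modules of $K(\cC)\otimes\mathbb{C}$. The claim is then Ostrik's theorem that the irreducible module with the central character in (d) has formal codegree $D/d_Z$ \cite[Theorem 2.13]{Ost}.
\end{proof}

\section{Twisting a Modular Category}\label{sec:twist}

In this section $\cZ$ is any modular category with positive dimensions.

\subsection{The Twisted Category}

Choose bases of the spaces $\Hom(Z,X\otimes Y)$ for $X,Y,Z$ simple. The matrix entries of the associator, the braiding and their inverses generate a finitely generated subring of $\mathbb{C}$. By Cassels' embedding theorem \cite{Cas}, this ring embeds in $\mathbb{Z}_p$ for some prime $p$. We extend the embedding to a field isomorphism $\mathbb{C}\cong\overline{\mathbb{Q}}_p$, and we give morphism spaces the $p$-adic topology.

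The pure braid group now acts on each $\Hom(Z,X_1\otimes\cdots\otimes X_n)$ through a group $GL_r(\mathbb{Z}_p)$, which is profinite. So the action extends continuously to the profinite completion, and Subsection~\ref{sub:GT} applies.

\begin{defn}
Let $\lambda\in\wh{\mathbb{Z}}^\times$ be the element such that $\sigma(\zeta^\lambda)=\zeta$ for every root of unity $\zeta$, and choose $(\lambda,f)\in\wh{GT}$. Let $\cZ'$ be $\cZ$ with the associator and braiding \eqref{eq:GT}. Let $\wh\cZ$ be obtained from $\cZ'$ by changing scalars along $\sigma$.
\end{defn}

Thus $\wh\cZ$ has the same objects and fusion rules as $\cZ$. On morphisms we have a $\sigma$-semilinear bijection $h\mapsto\wh h$ which respects composition and tensor product.

\begin{prop}\label{prop:same}
The category $\wh\cZ$ is modular, with the same dimensions, twists and $S$-matrix as $\cZ$. For simple $X$ and $Z$, the braidings of $\cZ$ and $\wh\cZ$ have the same eigenvalues on $\Hom(Z,X\otimes X)$.
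\end{prop}
\begin{proof}
Etingof and Penneys \cite[Theorem 1.1]{EP} show that a finite semisimple braided category with simple unit is rigid, provided that for each simple $X$ the unit is a summand of some $Y\otimes X$. This depends only on the fusion rules, so $\wh\cZ$ is a braided fusion category.

The eigenvalues of $c_{X,X}$ and of $c_{Y,X}c_{X,Y}$ are roots of unity. Passing to $\cZ'$ raises these operators to the power $\lambda$, and applying $\sigma$ restores their eigenvalues. This proves the last claim. It also shows that the double braiding of $\wh\cZ$ acts on $\Hom(Z,X\otimes Y)$ by $\theta_Z\theta_X^{-1}\theta_Y^{-1}$. Hence the scalars $\theta_X$ define a ribbon structure on $\wh\cZ$, and $\wh\cZ$ has trivial M\"uger centre. So $\wh\cZ$ is modular. By \eqref{eq:traces} it remains to show that its dimensions $\wh d_X$ equal $d_X$.

As $\wh d$ is a character of $K(\cZ)$, there is a simple $J$ with $\wh d_Z=S_{ZJ}/S_{\one J}$ for all $Z$. By \eqref{eq:traces} and the Verlinde formula for $\cZ$, the unnormalised $S$-matrix of $\wh\cZ$ is $T^{-1}S\Lambda ST^{-1}$, where $\Lambda$ is diagonal with entries
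\[ \Lambda_W=\frac{(S^{-1}TS)_{WJ}}{S_{\one W}S_{\one J}}. \]
This matrix is a multiple of a unitary matrix, so $|\Lambda_W|$ does not depend on $W$. The modular relation between $S$ and $T$ gives $|(S^{-1}TS)_{WJ}|=|S_{WJ}|$. Comparing with $W=\one$, we get $|S_{WJ}|=d_JS_{\one W}$ for all $W$. Therefore $|\wh d_W|=d_W$, and as $\wh d_W$ is real, $\wh d_W=\pm d_W$.

For simple $X$ we now have
\[ \sum_ZN_{XX}^Z\wh d_Z=\wh d_X^{\,2}=d_X^2=\sum_ZN_{XX}^Zd_Z. \]
So $\wh d_Z=d_Z$ for every summand $Z$ of $X\otimes X$. The braiding on $X\otimes X$ therefore has the same trace in both categories. By \eqref{eq:traces} this says that $\theta_X\wh d_X=\theta_Xd_X$.
\end{proof}

\subsection{Algebras and Coalgebras}

We call a coalgebra connected \'etale if its dual algebra is.

\begin{lem}\label{lem:alg}
A triple $(B,m,\eta)$ is a connected \'etale algebra in $\cZ$ if and only if $\wh B:=(B,\wh m,\wh\eta)$ is one in $\wh\cZ$. The same holds for coalgebras.
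\end{lem}
\begin{proof}
It is enough to compare $\cZ$ with $\cZ'$. The unit axioms and connectedness are the same in both. As $c_{B,B}$ has finite order and $c'_{B,B}=c_{B,B}^\lambda$, commutativity is also the same. Suppose that $m$ is commutative, and put $m_3=m\circ(m\otimes\id)$. The elements $w\in\wh F_2$ with $m_3\circ w=m_3$ form a closed subgroup $H$.

If $m$ is associative in $\cZ$, then $H$ contains the two double braidings $x$ and $y$. If $m$ is associative in $\cZ'$, then $H$ contains the two double braidings of $\cZ'$, which are $x^\lambda$ and $f^{-1}y^\lambda f$. In either case $H=\wh F_2$, so $m_3\circ f=m_3$. Given this, the two associativity equations
\[ m\circ(\id\otimes m)\circ a=m_3\qquad\text{and}\qquad m\circ(\id\otimes m)\circ a\circ f=m_3 \]
are equivalent.

Whether a subobject of $B$ is an ideal does not depend on the associator. So by Lemma~\ref{lem:simple}, separability is the same in both categories.

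For a coalgebra $(C,\Delta)$ we reverse all arrows. The ideals of the dual algebra correspond to the subobjects $E\subseteq C$ with $\Delta(E)\subseteq E\otimes E$, and this condition again does not involve the associator.
\end{proof}

\begin{rmk}
Duality does involve the associator. So the twist of the algebra $I(\one)$ need not be dual to the twist of the coalgebra $I(\one)^*$. This is why the regular module can move.
\end{rmk}

\section{The Galois Symmetry}\label{sec:sym}

We apply Section~\ref{sec:twist} to $\cZ=\cZ(\cC)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:alg}, the dual in $\wh\cZ$ of the coalgebra $\wh C$ is a Lagrangian algebra $A'$. We define $\wh\cC=\wh\cZ_{A'}$. By (L1) the centre of $\wh\cC$ is $\wh\cZ$, and the coalgebra attached to $\wh\cC$ in Section~\ref{sec:conv} is $\wh C$. Passing to the centre squares both $\dim$ and $\operatorname{FPdim}$. So by Proposition~\ref{prop:same}, $\wh\cC$ is pseudo-unitary of dimension $D$, and its centre has the required modular data.

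By Lemma~\ref{lem:alg}, $B\mapsto\wh B$ is a bijection on isomorphism classes of Lagrangian algebras. Using (L2), we define the bijection $\cM\mapsto\wh\cM$ by $B_{\wh\cM}=\wh{B_\cM}$.

The map $h\mapsto\wh h$ gives a semilinear isomorphism of convolution algebras
\[ \Hom_\cZ(C,B_\cM)\to\Hom_{\wh\cZ}(\wh C,B_{\wh\cM}). \]
It matches up the minimal idempotents $\delta_Y$. So by Proposition~\ref{prop:conv}(a) there is a bijection $Y\mapsto\wh Y$ with
\begin{equation}\label{eq:key}
\wh\phi(\wh Y)=\sigma(\phi(Y))\qquad\text{for all }\phi.
\end{equation}
By Proposition~\ref{prop:conv}(b), the rule $o_{\psi(u)}=\wh{o_u}$ defines a semilinear ring isomorphism $\psi:K(\cC)\otimes\mathbb{C}\to K(\wh\cC)\otimes\mathbb{C}$. It does not depend on $\cM$, and it satisfies
\begin{equation}\label{eq:chi}
\chi_Z(\psi(u))=\sigma(\chi_Z(u)).
\end{equation}

Taking $\phi=\delta_Y\circ e$ in \eqref{eq:key} and using Proposition~\ref{prop:conv}(c), we get $d_{\wh Y}^2/D=\sigma(d_Y^2/D)$. This proves (i) and defines the signs. Taking $\phi=\delta_{Y'}\circ o_U$, we get
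\[ N_{\psi(U)}(\wh Y,\wh{Y'})\,\frac{d_{\wh{Y'}}}{d_{\wh Y}}=N_U(Y,Y')\,\sigma\Big(\frac{d_{Y'}}{d_Y}\Big). \]
Together with (i) this proves (ii).

It remains to show that $\psi(K(\cC))=K(\wh\cC)$. Take $\cM=\cC$, and put $Y_0=\wh\one$ and $Q=\iEnd(Y_0)\in\wh\cC$. Write a simple $V\in\wh\cC$ as $\psi(u)$ with $u\in K(\cC)\otimes\mathbb{C}$. By (ii), Proposition~\ref{prop:conv}(d) and (e), \eqref{eq:chi} and \eqref{eq:unit}, we have
\begin{equation}\label{eq:Q}
[Q:V]=N_V(Y_0,Y_0)=\sigma([u:\one])=\sum_ZS_{\one_\sigma Z}\,\chi_Z(V)=[V\cdot F(\one_\sigma):\one].
\end{equation}
As $Q$ is self-dual, $Q\cong F(\one_\sigma)$. In particular $Q$ is a unit of $K(\wh\cC)$.

Let $L$ be the square integer matrix of the map $K(\wh\cC)\to K(\wh\cM)$ given by $V\mapsto V\otimes Y_0$. Since
\[ \Hom(V\otimes Y_0,V'\otimes Y_0)\cong\Hom(V,V'\otimes Q), \]
$L^{t}L$ is the matrix of right multiplication by $Q$. So $\det L=\pm1$, and $L$ maps $K(\wh\cC)$ onto $K(\wh\cM)$. By (ii) we have $\psi(U)\cdot Y_0=\pm\wh U$ for simple $U$, so $L$ also maps $\psi(K(\cC))$ onto $K(\wh\cM)$. As $L$ is invertible, the two lattices are equal.
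\end{proof}

For Theorem~\ref{thm:alg} we also need a consequence of the congruence property. The Galois symmetry of indicators is studied in \cite{DLN}; we include a proof of the case that we use.

\begin{lem}\label{lem:FS}
Let $\ell$ be coprime to the Frobenius--Schur exponent $n$ of $\cC$. Then there is a choice of $\sigma$ such that $\nu_\ell(U)=[F(\one_\sigma):U]$ for every simple $U$.
\end{lem}
\begin{proof}
Let $v$ be the row vector with entries $v_W=[F(W):U]$, and let $\xi$ be the standard column vector at $\one$. Then $\nu_\ell(U)=vT^\ell S\xi$ \cite[Theorem 4.1]{NS07}. The representation of $SL_2(\mathbb{Z})$ defined by the modular data of $\cZ(\cC)$ factors through $SL_2(\mathbb{Z}/n)$ \cite{NS10}, and diagonal matrices act by the signed Galois permutations \cite{DLN}.

The vector $\xi$ is fixed by $T$, and so by all upper unitriangular matrices. By Proposition~\ref{prop:conv}(d) and (e) we have $v_W=\sum_Z\chi_Z(U^*)S_{ZW}$. Only summands $Z$ of $I(\one)$ contribute, and these have trivial twist. So $v$ is fixed by $S^{-1}TS$, and hence by all lower unitriangular matrices. Now $T^\ell S\xi$ is the image of $\xi$ under
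\[ \begin{pmatrix}\ell&-1\\1&0\end{pmatrix}\equiv\begin{pmatrix}1&0\\\ell^{-1}&1\end{pmatrix}\begin{pmatrix}\ell&0\\0&\ell^{-1}\end{pmatrix}\begin{pmatrix}1&-\ell^{-1}\\0&1\end{pmatrix}\pmod n. \]
Hence $\nu_\ell(U)=\pm v_{\one_\sigma}$, where $\sigma$ and the sign do not depend on $U$. The sign is $+$ because $\nu_\ell(\one)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Apply Theorem~\ref{thm:main} to $\sigma^{-1}$. Let $\cM$ be the $\cC$-module category such that $\wh\cM$ is the regular module of $\wh\cC$, and let $Y$ be the simple object with $\wh Y=\one$. By Theorem~\ref{thm:main}(ii), $Y$ freely generates $K(\cM)$. For simple $U\in\cC$, the same identity and \eqref{eq:chi} give
\[ [\iEnd(Y):U]=[\psi(U):\one]=\sum_Z\frac{d_Z}{D}\,\sigma^{-1}(\chi_Z(U)). \]
This is an integer, so we may apply $\sigma$. As in \eqref{eq:Q}, the result is $[U\cdot F(\one_\sigma):\one]$. Thus $\iEnd(Y)\cong F(\one_\sigma)$.

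The algebra $\iEnd(Y)$ is connected and separable, and it has dimension $D/\sigma(D)$ by \eqref{eq:unit}. In a unitary fusion category such an algebra is isomorphic to a Q-system \cite{CGGH}, and so it defines an irreducible finite depth subfactor. This proves (i). Part (ii) follows from Lemma~\ref{lem:FS}.
\end{proof}

\section{The Case of $\cC(\mathfrak{sl}_N,k)$}\label{sec:A}

\subsection{Adams Operations}

Suppose that $\cC$ is modular, so that $\cZ(\cC)=\cC\boxtimes\cC^{\mathrm{rev}}$ and $I(\one)=\bigoplus_\alpha\alpha\boxtimes\alpha^*$. The modular invariant of $\cM$ is the matrix of multiplicities of the objects $\alpha\boxtimes\beta^*$ in $B_\cM$. For $\alpha\in\Irr(\cC)$ write $\chi_\alpha=\chi_{\alpha\boxtimes\alpha^*}$. By Proposition~\ref{prop:conv}(d) this is the usual character $U\mapsto S_{U\alpha}/S_{\one\alpha}$, formed with the $S$-matrix of $\cC$.

\begin{prop}\label{prop:mod}
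If $\cC$ is modular, then $\wh\cC$ is modular with the same modular data. With this identification, $\wh\cM$ has the same modular invariant as $\cM$, and $\psi$ is determined by $\chi_\alpha(\psi(U))=\sigma(\chi_\alpha(U))$.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:same}, the two factors of $\cZ(\cC)$ give modular subcategories $\cC_1,\cC_2\subseteq\wh\cZ$ which are each other's centralisers. The first has the modular data of $\cC$. As an object, $A'$ is $\bigoplus_\alpha\alpha\boxtimes\alpha^*$, whose only summand in $\cC_1$ is $\one$. So the tensor functor $F:\cC_1\to\wh\cC$ is fully faithful. It is an equivalence because both categories have dimension $D$.

The form of $A'$ also gives $F(\one\boxtimes\alpha)\cong F(\alpha\boxtimes\one)$. So the decomposition $\wh\cZ=\wh\cC\boxtimes\wh\cC^{\mathrm{rev}}$ respects labels. The claim on modular invariants follows, as $B_\cM$ and $B_{\wh\cM}$ have the same underlying object. The formula for $\psi$ is \eqref{eq:chi}.
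\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:typeA}]
We recall the classification of Kazhdan and Wenzl \cite{KW}. Take a fusion category with the fusion rules of $\cC(\mathfrak{sl}_N,k)$. Let $P\in\End(\square^{\otimes2})$ be the projection onto the exterior square, and let $v:\one\to\square^{\otimes N}$ be non-zero. There is a scalar $t$ such that $h=t(1-P)-P$ satisfies the braid relation, and a scalar $\tau$ such that $h_N\cdots h_1(\id\otimes v)=\tau\,(v\otimes\id)$. The pair $(t,\tau)$ determines the category up to a monoidal equivalence which preserves labels.

In $\cC$ we have $c_{\square,\square}=z\,h$ for some $z\neq0$ and some such $t$. By Proposition~\ref{prop:same} the same formula holds in $\wh\cC$, with the same $z$ and $t$. Naturality of the braiding gives $\tau=z^{-N}$ in both categories. So there is a label-preserving monoidal equivalence $\wh\cC\simeq\cC$. It is braided, since it preserves $c_{\square,\square}$ and $\square$ generates.

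Finally, $\chi_\alpha(U)$ is the value of the Weyl character of $U$ at an element $g_\alpha\in SU(N)$ of order dividing $2N(N+k)$. Applying $\sigma$ replaces $g_\alpha$ by $g_\alpha^\ell$. The theorem now follows from Proposition~\ref{prop:mod}.
\end{proof}

\subsection{The Pasquier Algebra}

Let $\cM$ be a module category over $\cC=\cC(\mathfrak{sl}_N,k)$. Choose an orthonormal basis $\{v_a\}$ of joint eigenvectors of the matrices $N_U$. We say that $a$ has exponent $\alpha$ if $N_Uv_a=\chi_\alpha(U)v_a$ for all $U$. The Pasquier algebra has structure constants
\[ M_{ab}^c=\sum_{Y\in\Irr(\cM)}\frac{v_a(Y)\,v_b(Y)\,\overline{v_c(Y)}}{d_Y/\sqrt D}. \]
Let $m_{\alpha\beta}^\gamma(\cM)$ be the sum of $|M_{ab}^c|^2$ over all $a,b,c$ with exponents $\alpha,\beta,\gamma$. There is a single term when these exponents have multiplicity one.

\begin{cor}\label{cor:pasq}
We have $\sigma(m_{\alpha\beta}^\gamma(\cM))=m_{\alpha\beta}^\gamma(\wh\cM)$. Hence the degree of $m_{\alpha\beta}^\gamma(\cM)$ over $\mathbb{Q}$ is at most the number of module categories with the modular invariant of $\cM$. If all of these have the same fusion matrices, up to relabelling, then $m_{\alpha\beta}^\gamma(\cM)$ is rational.
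\end{cor}
\begin{proof}
Write $N_U=\sum_\alpha\chi_\alpha(U)\Pi_\alpha$, where the $\Pi_\alpha$ are the spectral projections. Let $\wh\Pi_\alpha$ be the corresponding projections for $\wh\cM$. Applying $\sigma$ to the integer matrix $N_U$ gives $N_U=\sum_\alpha\chi_\alpha(\psi(U))\,\sigma(\Pi_\alpha)$. Comparing with Theorem~\ref{thm:main}(ii), and using the linear independence of characters, we get
\[ \wh\Pi_\alpha(\wh Y,\wh{Y'})=\epsilon(Y)\epsilon(Y')\,\sigma(\Pi_\alpha(Y,Y')). \]
On the other hand,
\[ m_{\alpha\beta}^\gamma(\cM)=\sum_{Y,Y'}\Pi_\alpha(Y,Y')\,\Pi_\beta(Y,Y')\,\Pi_\gamma(Y',Y)\,\frac{D}{d_Yd_{Y'}}. \]
Under $\sigma$, each of the four factors becomes $\epsilon(Y)\epsilon(Y')$ times the corresponding factor for $\wh\cM$. The signs cancel, which proves the first claim. The others follow from Theorem~\ref{thm:typeA}, since $\sigma$ was arbitrary.
\end{proof}

For $N=2$ the modular invariant determines the $ADE$ graph. So we recover the rationality found in \cite{PZ}, without computing any eigenvector.

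\end{document}
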